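# Algebraic independence of periods for connections with arbitrary accessory parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Siegel–Shidlovskii theorem determines the algebraic relations among values of E-functions. Its hypothesis on denominators is expected to hold only for differential equations of geometric origin. We prove the theorem, with Beukers' refinement and with no hypothesis on denominators, for all completely reducible polynomial systems over $\overline{\mathbb Q}$ with homogeneous irregular type and finite formal monodromy. This gives algebraic independence results for rapid decay periods of non-geometric connections. It also shows that the Dirichlet eigenvalues of $-d^2/dx^2+x^4$ on an interval with algebraic endpoints are transcendental.

## 1. Introduction

In [Hi], M. Hien attached to every flat algebraic connection an invertible matrix of periods, which compares de Rham cohomology with rapid decay homology. The arithmetic question behind this comparison is which algebraic relations the periods satisfy. For a connection $R\otimes e^{zf}$ with $R$ of geometric origin, their dependence on $z$ is described by E-functions. The theorem of Siegel and Shidlovskii [Sh], refined by Beukers [Be], says that relations among values of E-functions come from relations among the functions.

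The versions of this theorem known to us, including [An2] and [Ga], assume that the Taylor coefficients have small denominators (see [AF] for a recent account). Conjecturally this assumption forces geometric origin [An1], and it is not expected to survive when an accessory parameter is moved. Thus Siegel's work covers $y''=x^4y$, but is not known to apply to $y''=(x^4+1)y$.

We remove this assumption for the following class of connections. Call a system $Y'=AY$ with $A\in M_r(\overline{\mathbb Q}[x])$ **admissible** if

* it is completely reducible, and
* it has a formal fundamental matrix $\widehat H\exp(x^\rho\Omega)$ at infinity, where $\rho\in\mathbb Q_{>0}$, the matrix $\Omega$ is constant and diagonal, and $\widehat H$ is an invertible matrix of formal Puiseux series in $1/x$.

Normalize $Y(0)=I$, and let $G$ be the differential Galois group. Our main result, Theorem 5.3, states that
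$$\operatorname{trdeg}\ \overline{\mathbb Q}\big(Y(\alpha)\big)=\dim G\qquad\text{for every }\alpha\in\overline{\mathbb Q}^\times ,$$
and that every algebraic relation among the entries of $Y(\alpha)$ is the specialization of a functional one. Homogeneity of the exponential factors cannot simply be dropped, as $\exp(x^2-x)$ at $x=1$ shows. We do not treat irrational exponents, logarithmic terms, or systems that are not completely reducible.

The paper is organized as follows. The Laplace transform leads from an admissible system to flat bundles on projective curves. In section 2 we replace their individual Laurent coefficients by the linear forms that these coefficients define on a large space of sections. In section 3 we show that combinations of such forms are determined, on the whole de Rham moduli space, by short jets at one connection with finite monodromy. At that connection the denominators are small. The resulting count, Proposition 3.3, takes the place of Siegel's hypothesis. Section 4 proves a zero estimate, and section 5 constructs the auxiliary function and concludes.

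The outline of section 5 is Siegel's. The zero estimate is modelled on Roth's lemma, and its chain of zero sets is the device of Philippon [Ph] and Faltings [Fa]. That products of solutions with common accessory parameters satisfy linear relations independent of the parameters is suggested by the multiplication kernels of Kontsevich and Odesskii [KO]. We do not use those kernels.

## 2. Flat bundles on curves and their Laurent coefficients

We fix a number field $K\subset\mathbb C$ over which all fixed data are defined. The *house* of an algebraic number is the largest modulus of its conjugates. The letter $c$ denotes positive constants that depend only on the fixed data and may change from line to line. The integer $n$ is always large.

Let $C$ be a smooth projective connected curve of genus $g\ge2$. Let $w$ be a non-constant rational function whose poles all have the same order $b$. Choose $0\neq q\in K[w]$ vanishing at the finite branch values of $w$, such that the reduced divisor $D$ of poles of $w$ and zeros of $q$ has degree at least $2g+1$. Put $\partial=d/dw$. For a flat bundle $R$ on $C$, without singularities, put
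$$G_n=H^0(C,R(nD)).$$
There is a $b_0\geq1$ with $\partial G_n\subset G_{n+b_0}$.

Flat bundles of given rank, and more generally semistable $\lambda$-connections of degree zero, form a bounded family [Si1]. So there is an $n_0$ such that, for all of them and all $n\ge n_0$, the bundle $R(nD)$ is globally generated, has no $H^1$, and satisfies $G_{n+1}=H^0(\mathcal O(D))\,G_n$.

Fix a basis of $H^0(\mathcal O(D))$ containing $1$. A *monomial section* of $G_n$ is a product of $n-n_0$ basis elements with a member of a fixed basis of $G_{n_0}$. Let $\mathcal D_n$ be the span of the *monomial operators* $\varphi\,\partial^j/j!$, where $\varphi$ is a product of $n-b_0j$ basis elements. Then $\mathcal D_nG_{n'}\subset G_{n+n'}$ and $\mathcal D_n\mathcal D_{n'}\subset\mathcal D_{n+n'}$.

The next two lemmas hold over any algebraically closed extension of $K$. Their constants depend only on $C,w,q$ and the rank $r$ of $R$. We extend a covector $y\in R_P^\vee$ horizontally near $P$.

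**Lemma 2.1.** *For $s\in G_n$, $P\in D$ and $y\in R_P^\vee$, the Laurent series $y(s)$ is zero or has order at most $cn$.*

*Proof.* The subconnection $R'$ generated by $s$ has degree zero. The Wronskian $s\wedge\partial s\wedge\cdots$ is a non-zero section of $(\det R')(cnD)$, so it has at most $cn$ zeros. If $y|_{R'}\ne0$, compute the Wronskian in a horizontal basis of $R'^\vee$ containing $y$. Its order at $P$ is at least $\operatorname{ord}y(s)-cn$. ∎

**Lemma 2.2.** *If $R$ is irreducible and $n'\ge n_0$, then every linear map $G_n\to G_{n'}$ is induced by an operator in $\mathcal D_{n'+cn}$.*

*Proof.* We first show that if $s_1,\dots,s_k\in G_n$ are linearly independent, $k\le r$, and $s=(s_1,\dots,s_k)$, then
$$\mathcal D_{cn}\,s\supset G_{n_0}^k.\tag{2.1}$$
By Schur's lemma, $s$ generates $R^k$. Hence $s,\partial s,\dots,\partial^{rk-1}s$ is a basis over the function field. Cramer's rule gives a non-zero polynomial $\varphi(w)$ of degree at most $cn$ with $\varphi G_{n_0}^k\subset\mathcal D_{cn}s$. Since $\varphi'u=\partial(\varphi u)-\varphi\,\partial u$, the same inclusion holds for $\varphi'$, with $cn$ increased by $b_0$. Repeating this $\deg\varphi$ times gives (2.1).

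Let $P$ be a pole of $w$. Put $t=w^{-1/b}$ and $\theta=t\,d/dt=-bw\partial$. Expand $s\in G_n$ as $\sum s_at^a$ in a horizontal frame at $P$. For $-n\le a\le cn$, the section
$$\Pi_as=\prod_{-n\le j<a}(\theta-j)\,s$$
has order at least $a$ at $P$, and its coefficient of $t^a$ is a fixed non-zero multiple of $s_a$. Its other poles have order at most $c_1n$. Let $B_j$ be the space of sections with a pole of order at most $j$ at $P$, and poles of order at most $c_1n$ at the other points of $D$.

We have $\dim\mathcal D_L\ge L^2/c$, whereas killing $B_{n+2g}$ imposes at most $cn(L+n)$ conditions. So some non-zero $Q\in\mathcal D_{cn}$ kills $B_{n+2g}$. The kernel of $Q$ has dimension at most $cn$. Thus there is a least $j$ with $QB_j\neq0$, and $n+2g<j\le cn$.

On $B_j$, the operator $Q$ factors through the coefficient $s_{-j}$. By (2.1), there is a $y\ne0$ in $R_P^\vee$ such that, for every $u\in G_{n_0}$, the map $s\mapsto y(s_{-j})u$ on $B_j$ is induced by an operator in $\mathcal D_{cn}$. Compose this operator with $\varphi_a\Pi_a$, where the only pole of $\varphi_a$ is at $P$ and has exact order $j+a\geq 2g$. We obtain the maps $s\mapsto y(s_a)u$ on $G_n$.

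The forms $y(s_a)$ span $G_n^\vee$, by Lemma 2.1 and irreducibility. Multiplying by $H^0(\mathcal O((n'-n_0)D))$ finishes the proof. ∎

**Definition 2.3.** Fix poles $P_i$ of $w$, with repetitions allowed, and a parameter $t=w^{-1/b}$ at each. A **marked connection** is an irreducible flat bundle $R$ together with covectors $y_i\in R_{P_i}^\vee$, not all zero. Its **coefficient forms** are the maps $s\mapsto[t^a]\,y_i(s)$ on $G_n$, for $a\ge -n$. The *order* of such a form is $\max(a,0)$.

A **datum** $\xi$ is a finite family of marked connections over $K$, on possibly different curves. For a datum, $G_n$ and $\mathcal D_n$ denote the tensor products over its members. Monomial sections, monomial operators and coefficient forms are likewise tensor products. The order of a coefficient form is the largest order of its factors. We put $N_n=\dim G_n$.

Lemma 2.2 holds for data, by taking tensor products. Let $X$ be the moduli space of data with the same curves, ranks and marked points as $\xi$. It is a fine moduli space, smooth and geometrically irreducible (see §3.1). Put $m=\dim X$. The spaces $G_n^\vee$ form a vector bundle $\mathcal V_n$ on $X$, and coefficient forms are global sections of $\mathcal V_n$.

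Eisenstein's theorem on algebraic power series gives two estimates.

**(E1)** Let $\lambda$ be a coefficient form of order at most $L$, and let $Q\in\mathcal D_L$ be monomial. On $G_L$, and identically on $X$, the form $\lambda\circ Q$ is a $K$-linear combination of coefficient forms of order at most $cL$. The coefficients have house at most $e^{cL}$, and a common denominator at most $e^{cL}$ independent of $\lambda$ and $Q$. Here one uses $(\partial^j/j!)\,t^a=\binom{-a/b}{j}t^{a+bj}$.

**(E2)** At $\xi$, the value of a coefficient form of order at most $L$ on a monomial section of $G_n$ has house at most $e^{c(n+L)}$. Its denominator divides $c^{n+L}(n+L)!$, for an integer $c$.

**Lemma 2.4.** *There is a $c_0\geq1$ such that the coefficient forms of order at most $c_0n$ span $\mathcal V_n/\mathfrak m_\xi^2\mathcal V_n$.*

*Proof.* It suffices to treat one marked connection. Tensor the universal family with the dual of $\mathcal O_{X,\xi}/\mathfrak m_\xi^2$. This gives an extension of flat bundles
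$$0\to R\to\widetilde R\to R\otimes T_\xi X\to0,$$
with covectors $\tilde y_i$ extending $y_i$. The space $H^0(\widetilde R(nD))$ is dual to $\mathcal V_n/\mathfrak m_\xi^2\mathcal V_n$.

If the assertion fails, Lemma 2.1 gives a non-zero subconnection of $\widetilde R$ killed by all $\tilde y_i$. It meets $R$ trivially, so it contains a lift of $R\otimes v$ for some tangent vector $v\ne0$. This lift trivializes the deformation of $(R,(y_i))$ in the direction $v$, which is absurd. ∎

## 3. The compactified de Rham space (after C. Simpson)

### 3.1. The compactification

We recall some facts from [Si1], [Si2, §11] and [dCZ]. The moduli space $M$ of semisimple flat bundles of rank $r$ on $C$ is irreducible of dimension $2\gamma$, where $\gamma=r^2(g-1)+1$. The irreducible bundles form a smooth open subset $M^s$. For one marked connection, $X\to M^s$ is a bundle of projective spaces.

Simpson's compactification $\overline M$ is projective. It is the good moduli space of semistable $\lambda$-connections, with nilpotent Higgs bundles removed, modulo scaling. The equation $\lambda=0$ defines an effective $\mathbb Q$-Cartier divisor $H$. Its restriction to itself is pulled back, by the Hitchin map, from an ample class on a weighted projective space of dimension $\gamma-1$. Hence $H$ is nef, and $H^{\gamma+1}$ is numerically zero.

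Let $\Gamma\to\overline M$ be a map from a smooth projective curve, meeting $M^s$. After a finite cover of $\Gamma$, which we always make, it comes from a bundle $\mathcal E$ on $C\times\Gamma$ with a relative $\lambda$-connection
$$\mathcal E\to\mathcal E\otimes\Omega^1_C\otimes\mathcal H .$$
Here $\mathcal H$ is a line bundle on $\Gamma$ of degree $H\cdot\Gamma$, and $\lambda$ is a section of $\mathcal H$.

The line bundle $(\det R\Gamma(C,\mathcal E))^{-1}\otimes(\det\mathcal E_P)^{1-g}$ has trivial action of the automorphisms of polystable objects. So it descends to a $\mathbb Q$-line bundle $\Theta$ on $\overline M$ [Al, Theorem 10.3]. Choose an ample $H_1$ with $H_1-\Theta$ ample, and put
$$\mathcal L_n=nH+\tfrac1nH_1 .$$
This class is ample. Since $H^{\gamma+1}\equiv0$, its volume is bounded independently of $n$:
$$\mathcal L_n^{2\gamma}\le c.\tag{3.1}$$

### 3.2. A multiplicity estimate

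On a curve $\Gamma$ as above, let $\mathcal G_n$ be the direct image of $\mathcal E(nD)$. For $P\in D$, taking the $a$-th Laurent coefficient in a horizontal frame involves $a+n$ derivatives. It therefore defines a map
$$\mathcal G_n\to\mathcal E_P\otimes\mathcal H^{a+n}.\tag{3.2}$$
Normalize slopes by a formal rational twist of $\mathcal E$, so that $\deg\mathcal E_P=0$. Then $\deg\mathcal G_n=-\Theta\cdot\Gamma$.

**Lemma 3.1.** *Put $\ell=\mathcal L_n\cdot\Gamma$. Then $\mu_{\min}(\mathcal G_n)\ge-c\ell$, and $\mu_{\max}(\mathcal E_P)\le c\ell$ for $P\in D$. The constant is independent of $\Gamma$ and $n$.*

*Proof.* Take $n'=\lfloor n/(c+2)\rfloor$, with $c$ as in Lemma 2.2. The first Harder–Narasimhan piece $\mathcal F$ of $\mathcal G_{n'}$ has slope at least $-c\ell$. Each operator in $\mathcal D_{n-n'}$ gives a map $\mathcal F\otimes\mathcal H^{-n}\to\mathcal G_n$. By Lemma 2.2, the sum of the images contains $\mathcal G_{n'}$ generically. So the part $\mathcal G^+\subset\mathcal G_n$ of slopes at least $-c\ell$ contains $\mathcal G_{n'}$.

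The map (3.2) with $a=-n'$ is generically onto on $\mathcal G^+$. Hence $\mu_{\min}(\mathcal E_P)\ge-c\ell$. Since $\mathcal E_P$ has degree zero and rank $r$, also $\mu_{\max}(\mathcal E_P)\le c\ell$.

Finally, $\mathcal G_n/\mathcal G^+$ is a quotient of $\mathcal G_n/\mathcal G_{n'}$, which is an iterated extension of the bundles $\mathcal E_P$. This proves the first assertion. ∎

**Proposition 3.2.** *Consider one marked connection, and fix $R_1\in M^s$. Let $\Lambda\in H^0(X,\mathcal V_n^{\otimes p})$ be a linear combination of products of $p$ coefficient forms whose orders have sum at most $T$, where $T\ge pn$. If $\Lambda$ vanishes to order $cT/n$ along the fibre over $R_1$, then $\Lambda=0$.*

*Proof.* Blow up $R_1\in\overline M$, with exceptional divisor $\Xi$. We claim that
$$\Xi\cdot\Gamma\le c\,\mathcal L_n\cdot\Gamma$$
for every curve $\Gamma$ in the blow-up. We may assume that $\Gamma$ meets $\Xi$ without lying in it.

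Choose a point $R\ne R_1$ of $M^s$ on $\Gamma$, and a pole $P$ of $w$. Let $c_1$ be the constant of Lemma 2.1 in rank $r+r^2$. Let $W$ be the space of series $\sum_{j\le r}y_j(s_j)$, with $s_j\in G_n(R_1)$ and $y_j\in R_{1,P}^\vee$, truncated after $t^{c_1n}$.

For non-zero $s\in G_n(R)$ and $y\in R_P^\vee$, the truncation of $y(s)$ is not in $W$. Otherwise, by Lemma 2.1, the covector $(y,-y_1,\dots,-y_r)$ would kill the subconnection of $R\oplus R_1^r$ generated by $(s,s_1,\dots,s_r)$. But this subconnection contains $R$.

Choose a linear form on truncated series that kills $W$ but not $y(s)$. By (3.2) it gives a non-zero map $\mathcal G_n\to\mathcal E_P\otimes\mathcal H^{cn}$ that vanishes on the pull-back of $\Xi$. The claim follows from Lemma 3.1.

Thus $\mathcal L_n-\varepsilon\Xi$ is ample for a fixed rational $\varepsilon>0$. Let $\Gamma$ be a general complete intersection curve for a multiple of this class. By (3.1),
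$$\frac{\mathcal L_n\cdot\Gamma}{\Xi\cdot\Gamma}=\frac{\mathcal L_n^{2\gamma}}{\varepsilon^{2\gamma-1}}\le c .$$
If $\Lambda\ne0$, it gives a non-zero section on $\Gamma$ of
$$(\mathcal G_n^\vee)^{\otimes p}\otimes\operatorname{Sym}^p\Big(\bigoplus_i\mathcal E_{P_i}\Big)\otimes\mathcal H^{T+pn}.$$
In characteristic zero, $\mu_{\max}$ is additive under tensor products. So this bundle has $\mu_{\max}\le c(T/n)\,\mathcal L_n\cdot\Gamma$. If $\Lambda$ vanishes to order $J$ over $R_1$, the section has at least $J\,\Xi\cdot\Gamma$ zeros. Hence $J\le cT/n$. ∎

### 3.3. Counting integral sections

**Proposition 3.3.** *Fix a datum. Let $T\ge pn$, $L\ge n$ and $h\ge0$. Consider products of $p$ coefficient forms whose orders are at most $L$ and have sum at most $T$. Their $\mathcal O_K$-linear combinations with coefficients of house at most $e^h$ define at most*
$$\exp\big(c\,N_n^{\,p}\,(T/n)^m\,(h+TL/n)\big)$$
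*distinct sections of $\mathcal V_n^{\otimes p}$. If one counts only sections of the subbundle $\mathcal V_n^{\otimes p'}\otimes(\det\mathcal V_n)^{\otimes p''}$, where $p=p'+N_np''$, then $N_n^{\,p}$ may be replaced by $N_n^{\,p'}$.*

*Proof.* For each member of the datum, choose $R_1\in M^s$ with finite monodromy. Such a point exists because $\pi_1(C)$ surjects onto the Heisenberg group modulo $r$. We take $K$ to contain its field of definition. Take an algebraic universal family on an étale neighbourhood of $R_1$, with coordinates $u$ centred at $R_1$, and a local basis of $\mathcal G_n$ consisting of monomial sections.

Apply Proposition 3.2 to each tensor factor, with $J=cT/n$. A section is then determined by its values on the basis tensors, regarded as homogeneous polynomials in the covectors, modulo $(u)^J$. This amounts to at most $cN_n^p(T/n)^m$ numbers. In the second case of the statement, each determinant needs only one basis tensor, so $N_n^{p'}$ replaces $N_n^p$.

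It remains to bound these numbers. At $u=0$ there is an algebraic horizontal frame near each $P_i$. In a frame extending it, the connection matrix is an algebraic power series in $(t,u)$ that vanishes at $u=0$. So the coefficient of $u^\beta$ in the horizontal frame involves at most $|\beta|$ integrations in $t$.

Let $s$ be a monomial section, and let $a\le L$. By Eisenstein's theorem, the coefficient of $u^\beta t^a$ in $y_i(s)$ has house at most $c^{\,n+L+|\beta|}$. Its denominator divides
$$c^{\,n+L+|\beta|}\operatorname{lcm}(1,\dots,n+L)^{|\beta|}.$$
There are at most $e^{cpL}$ products of coefficient forms. Our numbers therefore have a common denominator at most $e^{c(p+J)L}$, and house at most $e^{h+c(p+J)L}$. Counting algebraic integers of bounded house gives the result. ∎

## 4. The zero estimate

From now on $h=n\sqrt{\log n}$, and $n$ runs through an infinite set of integers. Fix $d\ge1$. For $a=jdn+a'$ with $0\le a'<dn$, put
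$$\omega_a=(n!)^j\,\lfloor a'/d\rfloor!\,.$$
The ratios $\omega_{a+a'}/(\omega_a\omega_{a'})$, for all $a,a'\geq0$, have absolute value and a common denominator $e^{O(n)}$. The same holds for $\omega_a/\lfloor a/d\rfloor!$ and its inverse when $a=O(n)$. Both facts follow from the usual bounds for binomial coefficients and their least common multiples.

**Definition 4.1.** Let $\Delta=\sum_a\Lambda_ax^a/\omega_a$ be a series depending on $n$, where the $\Lambda_a$ are $K$-linear combinations of coefficient forms of a fixed datum. We call $\Delta$ **small** if, in every range $a=O(n)$, the forms that occur have order $O(n)$, and their coefficients have house $e^{O(h)}$ and a common denominator $e^{O(n)}$.

Smallness is preserved by $d/dx$ and by multiplication by $\exp(ux^d)$ with $u\in K$. It is also preserved by tensor products, for which the data are concatenated. For $s\in G_n$, write $\Delta_s\in K[[x]]$ for the value of $\Delta$ at $\xi$ on $s$.

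**Theorem 4.2.** *Fix $\alpha\in K^\times$ and $\varepsilon>0$. Let $\Delta$ be a small polynomial of degree $O(n)$. Let $\nu,\kappa\ge\varepsilon n$ be integers with $\nu+\kappa\le n$. Suppose that $\Delta_s$ vanishes to order greater than $\kappa$ at $\alpha$ for every $s\in G_{\nu+\kappa}$. If $n$ is large, then $\Delta_s=0$ for every $s\in G_\nu$.*

### 4.1. Proof of Theorem 4.2

Suppose the conclusion fails. We shall construct more integral sections than Proposition 3.3 allows.

*A component of high multiplicity.* Put $S=\lfloor\kappa/(m+1)\rfloor$. For $0\le i\le m+1$, let $V_i\subset X\times\mathbb G_m$ be the common zero set of the derivatives $\partial_x^j\Delta$, $j\le iS$, regarded as sections of $\mathcal V_{\nu+iS}$.

These sets decrease and contain $(\xi,\alpha)$. The set $V_0$ does not contain $\{\xi\}\times\mathbb G_m$, so it has dimension at most $m$. Hence some $V_i$ and $V_{i+1}$ have a common $K$-irreducible component $Z$ through $(\xi,\alpha)$. Put $\delta=\dim Z$. Let $(\mathcal O,\mathfrak m)$ be the local ring of $X\times\mathbb G_m$ at $Z$. It is regular of dimension $m+1-\delta$.

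The variety $Z$ is not of the form $Z_0\times\mathbb G_m$. So there is a $u\in\mathfrak m$ for which $\partial_xu$ is a unit. Consider the $\mathfrak m$-primary ideals
$$\mathfrak q_j=\{\varphi:\partial_x^{j'}\varphi\in\mathfrak m\text{ for all }j'\le j\}.$$
The powers of $u$ show that they decrease strictly. Thus $\mathfrak q=\mathfrak q_S$ has colength at least $S$. Since $\mathcal O$ is regular, its multiplicity is also at least $S$.

Put $n'=\lfloor S/(c+1)\rfloor$, with $c$ as in Lemma 2.2, and write $\mathcal V=\mathcal V_{n'}$ and $N=N_{n'}$. We use two sets of sections of $\mathcal V$:

* $\Sigma_0$ consists of the coefficient forms of order at most $c_0n'$.
* $\Sigma_1$ consists of the sections $(x^j\partial_x^j\Delta/j!)\circ Q$, with $j\le iS$ and $Q\in\mathcal D_{\nu+iS+cn'}$ monomial.

By (E1), the members of $\Sigma_1$ are small, uniformly and with one common denominator. Let $I\subset\mathcal V\otimes\mathcal O$ be the submodule they generate. By Lemma 2.2, they generate $\mathcal V$ at every point outside $V_i$. Hence $I$ has finite colength. Each $Q$ maps $G_{n'}$ into $G_{\nu+(i+1)S}$, and $Z\subset V_{i+1}$. Hence $I\subset\mathfrak q\mathcal V$.

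We now keep $n$ fixed and let an integer $l$ tend to infinity. The constants below are independent of both $n$ and $l$. For large $l$,
$$\operatorname{length}\big(\mathcal V^{\otimes l}/I^{\otimes l}\big)\ \ge\ N^l\operatorname{length}(\mathcal O/\mathfrak q^l)\ \ge\ c^{-1}N^l\,n\,l^{\,m+1-\delta}.\tag{4.1}$$

*A composition series.* By Lemma 2.4, the determinants of $N$ members of $\Sigma_0$ define a rational map from $X$ to a projective space that is unramified at $\xi$. So $\mathfrak m$ is generated by homogeneous polynomials in these determinants, with coefficients in $\mathcal O_K[x]$.

Choose $o$ with $\mathfrak m^o\mathcal V\subset I$. There are then an integer $p''$ and a finite set $\Sigma_2$ of such polynomials, all of degree $p''$, containing generators of $\mathfrak m^j(\det\mathcal V)^{p''}$ for every $j\le o$. These choices are independent of $l$.

Put $I_k=I^{\otimes k}\otimes\mathcal V^{\otimes(l-k)}$, and refine the filtration by the modules $\mathfrak m^jI_k+I_{k+1}$. We obtain a composition series of
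$$(\mathcal V^{\otimes l}/I^{\otimes l})\otimes(\det\mathcal V)^{p''}$$
whose successive quotients are generated by sections $\gamma_1,\gamma_2,\dots$. Each $\gamma_j$ is a product of $l$ members of $\Sigma_0\cup\Sigma_1$ and one member of $\Sigma_2$. The number of these sections is the length in (4.1). It is at most $N^l\operatorname{length}(\mathcal O/\mathfrak m^{ol})=e^{O(ln)}$.

*Many sections on $Z$.* We construct a set $\mathcal B$ of sections of $\mathcal V^{\otimes l}$, with pairwise distinct restrictions to $Z$, such that
$$\log\#\mathcal B\ \ge\ c^{-1}N^l\,l^{\delta+1}\,n\log n.\tag{4.2}$$
By Lemma 2.4, the products of $l$ members of $\Sigma_0$ span the $l$-jets of $\mathcal V^{\otimes l}$ at $\xi$. So on any subvariety of dimension $\delta'$ through $\xi$, at least $N^l\binom{l+\delta'}{\delta'}$ of them are linearly independent.

Suppose first that $x=\alpha$ on $Z$. Take $\delta'=\delta$, and form all combinations of these independent products with coefficients
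$$\sum_{j<l}b_j\,(x^{dn}/n!)^j,\qquad b_j\in\mathbb Z,\quad 0\le b_j<\sqrt{n!}.$$
These coefficients have distinct values at $\alpha$, because $0<|\alpha|^{dn}/\sqrt{n!}<1/2$. This gives (4.2).

Suppose next that $x$ is not constant on $Z$. Take products that are independent on $Z\cap\{x=\alpha\}$, which has dimension $\delta-1$ at $(\xi,\alpha)$. They are independent over $K[x]$ on $Z$. Use the coefficients $\sum_{a<ln}b_ax^a/\omega_a$, with integers $0\le b_a<e^{ln}$. This gives (4.2), even with $n^2$ in place of $n\log n$.

*The contradiction.* The sections
$$\sum_j\gamma_j\otimes\beta_j,\qquad\beta_j\in\mathcal B,$$
are pairwise distinct. Indeed, if two choices first differ at the index $j$, their difference is non-zero in the $j$-th quotient of the composition series tensored with $\mathcal V^{\otimes l}$. By (4.1) and (4.2), the logarithm of their number is at least
$$c^{-1}N^{2l}\,l^{m+2}\,n^2\log n .$$

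On the other hand, they are polynomials in $x$ of degree $O(ln)$. Multiply them by one integer of size $e^{O(ln)}$. Each coefficient of $x^a/\omega_a$ is then a section of $\mathcal V^{\otimes2l}\otimes(\det\mathcal V)^{p''}$ of the kind counted in Proposition 3.3, with $L=O(n)$, $T=O(ln)$ and house $e^{O(lh)}$. The fixed set $\Sigma_2$ does not affect these bounds once $l$ is large. So the logarithm of their number is at most
$$c\,ln\cdot N^{2l}\,l^m\cdot lh .$$
It follows that $n\log n\le ch$, which is false for large $n$. ∎

## 5. Values and period integrals

### 5.1. The Laplace transform

Let $Y'=AY$ be admissible. After replacing $x$ by a power of $x$, we may assume that $\rho=d$ is an integer and that $\widehat H$ consists of Laurent series. The entries of $\Omega$ are algebraic, and we include them in $K$. Let $E=K[x]^r$ be the module of row vectors, with derivative $s\mapsto s'+sA$.

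**Lemma 5.1.** *There is a datum $\xi$ and, for every large $n$, a set of $K$-linear maps $\sigma:G_n\to E$ with the following properties. The denominators are independent of $\sigma$.*

1. *The maps $\sigma$ span $\operatorname{Hom}_K(G_n,E\otimes K(x))$ over $K(x)$.*
2. *For a monomial section $s$, the vector $\sigma(s)$ has degree at most $cn$. Its coefficients have house and a common denominator at most $e^{cn\log n}$.*
3. *Each entry of $s\mapsto\sigma(s)Y$ is the value at $\xi$ of a series $\sum\Lambda_ax^a/\omega_a$, where $\Lambda_a$ is a combination of coefficient forms of order at most $c(n+a)$. For $a=O(n)$, the coefficients have house and a common denominator $e^{O(n)}$.*

*Proof.* Put $z=x^d$, and regard $\mathsf M=x^{1/2}E[1/x]$ as a connection on the punctured $z$-line. It is semisimple. Its monodromy at $0$ and its formal monodromy at $\infty$ have finite order. Their exponents lie in $(\frac12+\mathbb Z)/d$, so none is an integer. Hence $\mathsf M$ is also semisimple over the Weyl algebra [Ka, §2.9].

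Let $\mathsf N$ be a simple summand, and put $w=\partial_z$ and $\partial_w=-z$. The module $\mathsf N$ is regular at $z=0$, and its exponential factors are linear in $z$. By stationary phase [Ma, Ch. XII], it is therefore regular singular everywhere on the $w$-line. Its vanishing cycles at finite values of $w$ are its formal components at $z=\infty$. Its nearby cycles at $w=\infty$ are its vanishing cycles at $z=0$.

All these monodromies have finite order and no eigenvalue $1$. Hence $\mathsf N$ has no $K[w]$-torsion, and all its local monodromies on the $w$-line are finite.

Choose a Galois cover $w:C\to\mathbb P^1$ of genus at least two that kills these local monodromies, with $2d\mid b$. Choose $q$ as in section 2, vanishing at the singular points. The pull-back of $\mathsf N$ extends to a semisimple flat bundle on $C$. Let $R$ be an irreducible summand. The trace is a non-zero horizontal map
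$$\operatorname{tr}:\Gamma(C\smallsetminus D,R)\to\mathsf N[1/q].$$

For a non-integral rational number $\tau$, put $g(\tau)=\Gamma(\tau+1)/\Gamma(\tau-\lfloor\tau\rfloor)\in\mathbb Q^\times$. The formal Laplace transform
$$z^\tau\mapsto g(\tau)\,w^{-\tau-1}$$
is compatible with $w=\partial_z$ and $\partial_w=-z$. Pair with a column of $Y$ and apply this transform. The result extends to a horizontal map $\mathsf N[1/q]\to K((t))$.

Its composite with the trace has the form $\sum_iy_i(s)$. Here $i$ runs over the embeddings of $K(C)$ in $K((t))$ with $w\mapsto t^{-b}$, and the $y_i$ are horizontal covectors. We mark $R$ with these covectors, for all columns of $Y$. They are not all zero.

For a monomial operator $Q\in\mathcal D_{cn}$, define
$$\sigma(s)=x^{-1/2}\,\frac{z^{L}}{L!}\;q^{L'}\operatorname{tr}(Qs).$$
Here $L'$ is a fixed multiple of $n$, large enough that $q^{L'}\operatorname{tr}(Qs)\in\mathsf N$. Then $L$ is a fixed multiple of $n$, large enough that $\sigma(s)\in E$.

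Property 2 holds because $\sigma(s)$ arises from fixed data by $O(n)$ multiplications and differentiations, and by division by two factorials.

The coefficient of $x^a$ in an entry of $\sigma(s)Y$ is
$$\frac1{L!\,g(\tau)}\sum_i[w^{-\tau-1}]\;q^{L'}Q\,y_i(s),\qquad\tau=\frac{a+1/2}{d}-L .$$
For $a=O(n)$, the numbers $\omega_a/(L!\,g(\tau))$ have absolute value and a common denominator $e^{O(n)}$. This is Siegel's estimate for quotients of Pochhammer symbols with rational parameters [Sh, Ch. 5]. Together with (E1), it gives property 3.

Choose a fixed section $s_0$ with $\eta=q^{L'}\operatorname{tr}(s_0)\ne0$. The elements $w^j\eta=\partial_z^j\eta$, for $j<dr$, span $\mathsf N\otimes K(z)$. By Lemma 2.2, our maps therefore span all maps from $G_n$ to $x^{-1/2}\mathsf N\otimes K(z)$.

Finally, let $\xi$ consist of the marked connections attached to all the simple summands of $\mathsf M$. Multiply each $\sigma$ by coefficient forms of order at most $c_0n$ on the other tensor factors. Then property 1 holds. Property 2 persists by (E2), and property 3 is unaffected. ∎

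### 5.2. The auxiliary function

**Proposition 5.2.** *Let $v$ be a solution of an admissible system, with $v(\alpha)\in K^r$ for some $\alpha\in K^\times$. Let $r_k$ be the rank over $K(x)$ of the monomials of degree $k$ in $v$. Let $\rho_k$ be the dimension over $K$ of the span of the monomials of degree $k$ in $v(0)$. Then $r_k\le c\rho_k$ for all $k\ge2$.*

*Proof.* We make the reduction of §5.1 and use the datum of Lemma 5.1. The constants $c$ below are independent of the parameters $B,k,p$. We first choose a large integer $B$, and then put $B'=cB\ge2$ for a large integer $c$. We shall derive a contradiction from
$$r_k>cB\,(B')^{m+2}\rho_k.\tag{5.1}$$

*Choice of a scale.* Let $\mathcal A(p)$ be the set of $\mathcal O_K$-combinations, with coefficients of house at most $e^{ph}$, of products of $p$ coefficient forms whose orders have sum at most $2c_0pn$. Put $n(p)=\lfloor(1-1/p)n\rfloor$. Write the number of linear forms that $\mathcal A(p)$ induces on $G_{n(p)}^{\otimes p}$ at $\xi$ as
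$$\exp\big(h\,N_{n(p)}^{\,p}\,\psi_n(p)\big).$$
By Lemma 2.4 and Proposition 3.3, for fixed $p\ge2$ and large $n$,
$$1\le\psi_n(p)\le cp^{m+1}.$$
Apply this to a sufficiently long finite sequence $k,B'k,(B')^2k,\dots$. We find a fixed $p\ge k$ such that, for infinitely many $n$,
$$\psi_n(B'p)\le(B')^{m+2}\,\psi_n(p).\tag{5.2}$$
Put $n_1=n(p)$, $n_2=n(B'p)$ and $T=Bpn$. Then $(N_{n_2}/N_{n_1})^{p+k}\le c$.

*The box principle.* Let $\mathcal F$ be the $K[x]$-module spanned by the monomials of degree $k$ in $v$. It is free of rank $r_k$, and it is a quotient connection of $\operatorname{Sym}^kE$. Consider the maps $G_n^{\otimes k}\to\mathcal F$ of the form
$$s_1\otimes\cdots\otimes s_k\mapsto\prod_i\sigma_i(s_i)v .$$
By Lemma 5.1, we can choose $r_kN_{n_1}^k$ of them, denoted $\Phi_j$, whose restrictions to $G_{n_1}^{\otimes k}$ are linearly independent over $K(x)$. Form the maps
$$F=\sum_j\sum_{a<pn}\frac{x^a}{\omega_a}\,\Lambda_{j,a}\otimes\Phi_j\;:\;G_n^{\otimes(p+k)}\to\mathcal F,\qquad\Lambda_{j,a}\in\mathcal A(p).$$
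The logarithm of the number of their restrictions to $G_{n_1}^{\otimes(p+k)}$ is
$$r_k\,pn\,h\,N_{n_1}^{p+k}\,\psi_n(p).\tag{5.3}$$

Substitute $v=Yv(0)$, and use a $K$-basis of the span of the monomials in $v(0)$. For $a<T$, the coefficient of $x^a/\omega_a$ in $F$ then consists of $\rho_k$ linear forms. After multiplication by one integer of size $e^{O(n)}$, each is an $\mathcal O_K$-combination of products of $p+k$ coefficient forms. The house is at most $e^{2ph}$, and the orders have sum at most $c_0B'pn$.

To count these forms, take $N_{n_2}^{B'p-p-k}$ of them. Tensor them with the members of a basis of $(G_{n_2}^\vee)^{\otimes(B'p-p-k)}$ supplied by Lemma 2.4, and add the results. The sum lies in $\mathcal A(B'p)$, and it determines the chosen forms at level $n_2$.

So the logarithm of the number of possibilities for $F\bmod x^T$ on $G_{n_2}^{\otimes(p+k)}$ is at most
$$\rho_k\,T\,h\,N_{n_2}^{p+k}\,\psi_n(B'p).$$
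By (5.1) and (5.2), this is less than (5.3). Taking a difference of two maps, we obtain a map $s\mapsto F_s$ such that

* $F_s=O(x^T)$ for every $s\in G_{n_2}^{\otimes(p+k)}$, and
* $F_s\ne0$ for some $s\in G_{n_1}^{\otimes(p+k)}$.

*Vanishing at $\alpha$.* Let $s$ be a product of monomial sections of level $n_2$. By (E2) and Lemma 5.1, $F_s$ is a polynomial in $x$ and $v$, of degree at most $cpn$ in $x$. Its coefficients have house and a common denominator at most $e^{cpn\log n}$.

Put $\varepsilon_0=1/(1+\deg A)$. On $|x|\le n^{\varepsilon_0}$ we have $|v|\le e^{O(n)}$. The Schwarz lemma gives
$$|F_s(x)|\le e^{(c-\varepsilon_0B)\,pn\log n}\qquad\text{for }|x-\alpha|\le1 .$$
The first $n$ Taylor coefficients of $F_s$ at $\alpha$ lie in $K$, because $v(\alpha)\in K^r$. They have house and denominator at most $e^{cpn\log n}$. If $B$ was chosen large enough, Liouville's inequality forces them to vanish. By linearity,
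$$\operatorname{ord}_\alpha F_s\ge n\qquad\text{for all }s\in G_{n_2}^{\otimes(p+k)}.\tag{5.4}$$

*The Wronskian.* Let $\mathcal F(\nu)$ be the saturated subconnection of $\mathcal F$ generated by the $F_s$ with $s$ of level $\nu$. For $n_1\le\nu\le n_2$, its rank lies between $1$ and $r_k$. Put $\kappa=\lfloor(n_2-n_1)/r_k\rfloor$. There is a $\nu$, with $n_1\le\nu\le n_2-\kappa$, such that
$$\mathcal F':=\mathcal F(\nu)=\mathcal F(\nu+\kappa).$$
Let $r'$ be the rank of $\mathcal F'$.

From a fixed basis of the horizontal maps $\mathcal F\to K[[x]]$, choose $\phi_1,\dots,\phi_{r'}$ that are independent on $\mathcal F'$. Each $\phi_l$ is obtained by replacing the monomials in $v$ by fixed forms of degree $k$ in the entries of $Y$. So $s\mapsto\phi_l(F_s)$ is the value at $\xi$ of a small series.

The connection $\det\mathcal F'$ has rank one and no finite singularity. Its formal type is inherited from a tensor power of $E$. Its solutions are therefore the multiples of $\exp(ux^d)$, where $u$ belongs to a fixed finite subset of $K$. Hence
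$$\Delta_{s_1\otimes\cdots\otimes s_{r'}}=\exp(-ux^d)\,\det\big(\partial_x^{\,j_i}\phi_l(F_{s_i})\big)_{i,l}$$
is a polynomial when the $s_i$ have level $\nu+\kappa$. Up to a constant, it is the coordinate of $\bigwedge_i\partial_x^{j_i}F_{s_i}$ in a generator of $\det\mathcal F'$, so its degree is $O(n)$.

Choose $j_i<r_k$ so that $\Delta$ is non-zero at level $\nu$. Passing to a subsequence, we may assume that $r'$, $u$, the $j_i$ and the $\phi_l$ do not depend on $n$. After truncation in degree $O(n)$, the expression for $\Delta$ is a small polynomial for the datum $\xi$ repeated $r'(p+k)$ times.

The inclusion of $\mathcal F'$ in the entire functions is a non-zero horizontal map. After a constant complex change of basis, we may take it as $\phi_1$. Then (5.4) shows that $\Delta$ vanishes at $\alpha$ to order at least $n-r_k>\kappa$ at level $\nu+\kappa$. This contradicts Theorem 4.2. ∎

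### 5.3. Algebraic independence

**Theorem 5.3.** *Let $Y'=AY$ be admissible, with $Y(0)=I$ and differential Galois group $G$. Let $\alpha\in\overline{\mathbb Q}^\times$. Then*
$$\operatorname{trdeg}\ \overline{\mathbb Q}\big(Y(\alpha)\big)=\dim G .$$
*Every polynomial relation over $\overline{\mathbb Q}$ among the entries of $Y(\alpha)$ is the specialization at $x=\alpha$ of a polynomial relation over $\overline{\mathbb Q}[x]$ among the entries of $Y(x)$.*

*Proof.* Let $v$ consist of the constant $1$ and the entries of $Y(x)Y(\alpha)^{-1}$. It solves an admissible system, and $v(\alpha)$ is rational. We have $r_k\ge\binom{k+\dim G}{k}$. If $t$ is the transcendence degree in the statement, then $\rho_k=O(k^t)$. Proposition 5.2 gives $t\ge\dim G$.

Let $\mathcal R=\overline{\mathbb Q}[x][Y_{ij}]$ and $\mathcal R_\alpha=\mathcal R/(x-\alpha)$. The fraction field of $\mathcal R$ consists of meromorphic functions on $\mathbb C$. It is therefore a regular extension of $\overline{\mathbb Q}(x)$, and its transcendence degree is $\dim G$.

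The ring $\mathcal R$ is a union of connections on the affine line. Their horizontal sections at $\alpha$ give an isomorphism of algebras
$$\mathcal R\otimes_{\overline{\mathbb Q}[x]}\overline{\mathbb Q}[[x-\alpha]]\cong\mathcal R_\alpha\otimes_{\overline{\mathbb Q}}\overline{\mathbb Q}[[x-\alpha]].$$
So $\mathcal R_\alpha$ is a domain of dimension $\dim G$. The image of the evaluation map $\mathcal R_\alpha\to\mathbb C$ has dimension $t\ge\dim G$. Hence this map is injective, which proves both assertions. ∎

The theorem also applies to several points at once, because a direct sum of systems $Y(\alpha_ix)$ is admissible.

**Corollary 5.4.** *Let $s\ge1$ and $V=x^s+\sum_{0\le i<s/2-1}a_ix^i$, with arbitrary $a_i\in\overline{\mathbb Q}$. Let $y_1,y_2$ be the solutions of $y''=Vy$ with initial values $(1,0)$ and $(0,1)$ at $0$. For every $\alpha\in\overline{\mathbb Q}^\times$, any three of the numbers*
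$$y_1(\alpha),\quad y_1'(\alpha),\quad y_2(\alpha),\quad y_2'(\alpha)$$
*are algebraically independent. For $s\ge3$, every Dirichlet eigenvalue of $-d^2/dx^2+x^s$ on a real interval with algebraic endpoints is transcendental.*

*Proof.* Put $\rho=s/2+1$. The formal solutions are $x^{-s/4}\exp(\pm x^\rho/\rho)$ times power series in $x^{-1/2}$. A reducible equation would have a solution $Pe^Q$ with polynomials $P$ and $Q$. The negative exponent $-s/4$ excludes this. So the system is admissible. Its Galois group is connected and irreducible, hence equal to $\mathrm{SL}_2$. This proves the first assertion.

Suppose that $\lambda$ is an algebraic eigenvalue on $[\alpha,\beta]$, and take $V=x^s-\lambda$. If an endpoint is $0$, then $y_2$ vanishes at the other endpoint. If $\alpha=-\beta$ and $s$ is even, then $y_1$ or $y_2$ vanishes at $\beta$. Both cases are impossible.

In the remaining cases $\alpha^{s+2}\ne\beta^{s+2}$. So $Y(\alpha x)$ and $Y(\beta x)$ have different exponential factors. By Goursat's lemma, their joint Galois group is $\mathrm{SL}_2\times\mathrm{SL}_2$. Theorem 5.3 at $x=1$ shows that no entry of $Y(\beta)Y(\alpha)^{-1}$ vanishes. This contradicts the boundary conditions. ∎

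Finally, we return to rapid decay periods.

**Corollary 5.5.** *Let $U$ be a smooth variety of dimension $\delta$ over $\overline{\mathbb Q}$. Let $f:U\to\mathbb A^1$ be projective, with isolated quasi-homogeneous critical points. Let $R$ be any semisimple regular singular connection on $U$. Assume that the monodromy at infinity on $H^{\delta-1}(f^{-1}(t),R)$ has finite order and no eigenvalue $1$.*

*Then there are an integer $d\ge1$ and a basis of $H^\delta_{dR}(U,R\otimes e^{x^df})$ over $\overline{\mathbb Q}[x^{\pm1}]$ with the following property. The period matrix $\Pi(x)$, taken against a flat basis of rapid decay cycles, is entire and invertible. For every $\alpha\in\overline{\mathbb Q}^\times$, all algebraic relations among the entries of $\Pi(\alpha)\Pi(0)^{-1}$ are specializations of relations among the entries of $\Pi(x)\Pi(0)^{-1}$.*

*Proof.* For $z\ne0$, the spaces $H^\delta_{dR}(U,R\otimes e^{zf})$ are the fibres of the Fourier transform of $\mathcal H^0f_+R$. The period matrix is a fundamental solution of this connection [Hi], [HR]. The connection is semisimple, because projective direct images preserve semisimplicity [Mo].

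By stationary phase, it is regular at $0$ with finite monodromy. Its exponential factors at infinity are linear in $z$. Its formal monodromy is that of the vanishing cycles of $f$, which is finite. After a substitution $z=x^d$, it therefore extends to an admissible system. Now apply Theorem 5.3. ∎

Already on a curve, Corollary 5.5 covers systems whose solutions are not E-functions. It suffices to take $R$ of rank one and of infinite order. Indeed, the Laplace transform of an E-operator is a G-operator [An2], and a G-connection of rank one has finite monodromy [An1, Ch. VIII].

## References

[AF] B. Adamczewski, C. Faverjon, *The Siegel–Shidlovskii method revisited*, arXiv:2611.02907.

[Al] J. Alper, *Good moduli spaces for Artin stacks*, Ann. Inst. Fourier 63 (2013), 2349–2402.

[An1] Y. André, *G-functions and geometry*, Vieweg, 1989.

[An2] Y. André, *Séries Gevrey de type arithmétique I, II*, Ann. of Math. 151 (2000), 705–756.

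[Be] F. Beukers, *A refined version of the Siegel–Shidlovskii theorem*, Ann. of Math. 163 (2006), 369–379.

[dCZ] M. A. de Cataldo, S. Zhang, *Projective completion of moduli of t-connections on curves in positive and mixed characteristic*, arXiv:2104.12209.

[Fa] G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991), 549–576.

[Ga] C. Gasbarri, *Horizontal sections of connections on curves and transcendence*, arXiv:0910.1285.

[Hi] M. Hien, *Periods for flat algebraic connections*, Invent. Math. 178 (2009), 1–22.

[HR] M. Hien, C. Roucairol, *Integral representations for solutions of exponential Gauss–Manin systems*, Bull. Soc. Math. France 136 (2008), 505–532.

[Ka] N. Katz, *Exponential sums and differential equations*, Princeton University Press, 1990.

[KO] M. Kontsevich, A. Odesskii, *Multiplication kernels*, Lett. Math. Phys. 111 (2021).

[Ma] B. Malgrange, *Équations différentielles à coefficients polynomiaux*, Birkhäuser, 1991.

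[Mo] T. Mochizuki, *Wild harmonic bundles and wild pure twistor D-modules*, Astérisque 340 (2011).

[Ph] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986), 355–383.

[Sh] A. B. Shidlovskii, *Transcendental numbers*, de Gruyter, 1989.

[Si1] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I, II*, Publ. Math. IHÉS 79 (1994), 47–129, and 80 (1994), 5–79.

[Si2] C. Simpson, *The Hodge filtration on nonabelian cohomology*, Proc. Sympos. Pure Math. 62, Part 2 (1997), 217–281.
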